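\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Willmore submanifolds of every topological type]{Higher Willmore Submanifolds of Every Topological Type from Minimal Submanifolds with Planar Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The anomaly in the area of a minimal submanifold of hyperbolic space is a conformally invariant energy of its boundary, and generalizes the Willmore energy. We prove that every immersion of a closed manifold of even dimension at least four into a sphere, in any positive codimension, is regularly homotopic to infinitely many critical points of this energy. Their energies are integer multiples of that of a round sphere. They come from a second existence theorem: in every dimension at least three, any closed immersed submanifold of Euclidean space can, after finitely many points are removed, be deformed to a complete minimal submanifold of finite total curvature.
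\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Holography attaches a conformally invariant energy to each closed submanifold $\Lambda$ of even dimension $k$ in the sphere $S^n$. One views $S^n$ as the conformal infinity of hyperbolic space and spans $\Lambda$ by an asymptotically minimal submanifold. The regulated area of the latter behaves as
\[
\Area_\varepsilon=\frac{a_k}{\varepsilon^k}+\cdots+\frac{a_1}{\varepsilon}+\mathcal A\,\log\varepsilon+\mathcal O(1)\,.
\]
Graham and Witten~\cite{GW} showed that the \emph{area anomaly} $\mathcal A$ is conformally invariant, and that for surfaces it is a multiple of the Willmore energy. For hypersurfaces, and in the wider setting of singular Yamabe metrics, Arias, Gover and Waldron~\cite{AGW} expressed $\mathcal A$ as the integral of a submanifold $Q$-curvature. They also studied the \emph{minimal obstruction density} $B$, which prevents the minimal submanifold from being smooth at infinity. By work of Graham and Reichert~\cite{GR}, in hyperbolic space $B$ is the gradient of $\mathcal A$, in any codimension. Thus
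\[
B=0
\]
is a higher Willmore equation, of order $k+2$. We call its solutions \emph{Willmore immersions}.

The formal theory of these energies is well developed (see also~\cite{CGK,CKLTY}), and there is a regularity theory for critical points~\cite{Lan}. Much less is known about which closed manifolds carry a solution. For surfaces one can minimize in each genus~\cite{Simon,BK}. That route is closed already for $k=4$, where the energy of hypersurfaces of a fixed topological type is unbounded below~\cite{GR,Martino}. The closed solutions we are aware of for $k\geq4$ are conformally minimal or highly symmetric~\cite{GR}, and we know of no earlier existence theorem for a general manifold. Our main result shows that the higher Willmore equation imposes no topological restriction at all.

\begin{theorem}\label{main}
Let $k\geq4$ be even, let $n>k$, and let $f:\Lambda\to S^n$ be a smooth immersion of a closed $k$-manifold. Then there is a sequence of smooth Willmore immersions $F_i:\Lambda\to S^n$, each regularly homotopic to $f$, with
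\[
\mathcal A(F_i)=m_i\,\mathcal A(S^k)\,,\qquad m_i\in\mathbb N\,,\quad m_i\to\infty\,.
\]
Moreover, the $C^1$ distance from $F_i$ to $f$ tends to zero outside subsets of $\Lambda$ whose volume tends to zero.
\end{theorem}

Here volume is measured with the metric induced by $f$. The anomaly $\mathcal A(S^k)$ of a round sphere is non-zero, so each regular homotopy class contains infinitely many conformally inequivalent solutions.

We follow Bryant's idea~\cite{Bryant} of obtaining closed Willmore surfaces by adding the point at infinity to minimal surfaces with planar ends. In dimension two such surfaces are supplied by the Weierstra\ss\ representation. In higher dimensions they are supplied by our second theorem, which holds for both parities of $k$. Planar ends are defined in Section~\ref{ends}.

\begin{theorem}\label{minimal}
Let $n>k\geq3$, and let $f:\Lambda\to\R^n$ be a smooth immersion of a closed $k$-manifold. Then there are finite sets $P_i\subset\Lambda$ with $|P_i|\to\infty$, and complete minimal immersions
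\[
F_i:\Lambda\setminus P_i\to\R^n
\]
with a planar end at each puncture. Each $F_i$ extends to a $C^1$ immersion of $\Lambda$ into $S^n=\R^n\cup\{\infty\}$ that is regularly homotopic to $f$. The $C^1$ distance from $F_i$ to $f$ tends to zero outside subsets of $\Lambda$ whose volume tends to zero.
\end{theorem}

These minimal submanifolds have finite total curvature, meaning that their second fundamental form lies in $L^k$. Anderson~\cite{Anderson} proved that every complete minimal submanifold of finite total curvature is a closed manifold with finitely many punctures. Theorem~\ref{minimal} is a converse: every closed manifold that immerses in $\R^n$ occurs.

The closest earlier result is due to Fakhi and Pacard~\cite{FP}. They produced minimal hypersurfaces with any number of planar ends by gluing catenoids, one at a time, to a hypersurface that is already minimal. This does not change the compactified manifold, which in their examples is a sphere. Further examples, assembled from hyperplanes and catenoids, are given in~\cite{Coutant}. We use the weighted analysis of the catenoid from~\cite{FP}, but we start from a submanifold that is far from minimal. Its mean curvature is regarded as a distributed force, to be cancelled by very many point forces. Each point force is exerted by a small catenoid whose other end runs off to infinity. Arrays of small necks are familiar from doubling constructions~\cite{BP,KY}, where the necks must be balanced against each other. Here each neck has an end of its own. As a result, no balancing condition, symmetry or non-degeneracy hypothesis is needed.

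We note two limitations. The immersions of Theorem~\ref{main} are not embeddings, because $m_i$ sheets pass through one point. Also, the method relies on minimal submanifolds being critical, so it says nothing about the other energy in~\cite{AGW}, the singular Yamabe volume anomaly.

Section~\ref{Sec:ends} reduces Theorem~\ref{main} to Theorem~\ref{minimal}. A single neck is constructed in Section~\ref{Sec:necks}, and both theorems are proved in Section~\ref{Sec:global}. Section~\ref{Sec:ex} lists some consequences.

\subsection{Conventions}
We write $\R^n=\R^k\times V$ with $V=\R^{n-k}$, and identify $S^n$ with $\R^n\cup\{\infty\}$ by stereographic projection. For $x\in\R^k$ we put $r=|x|$ and
\[
G(x)=\frac{r^{2-k}}{k-2}\,.
\]
The closed ball of radius $R$ in $\R^k$ is $D_R$. The Laplacian $\Delta$ is negative semidefinite. For an immersion $Y$ into $\R^n$, the trace of the second fundamental form is denoted by $\HH(Y)$. Regular homotopies are paths of $C^1$ immersions. We use Morrey's theorems~\cite{Morrey} that $C^1$ weak solutions of the minimal surface system, and smooth solutions of analytic elliptic systems, are analytic. A H\"older exponent $\alpha\in(0,1)$ is fixed throughout.

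\section{The Area Anomaly and Planar Ends}\label{Sec:ends}

\subsection{The obstruction density and $Q$-curvature}
Let $k$ be even, and consider smooth immersions of $k$-manifolds into a Riemannian manifold $(N^n,g)$ with $n>k$. We need only the following known facts.
\begin{enumerate}[(A)]
\item The obstruction $B$ is a normal vector field given by a natural differential expression. A conformal change of $g$ multiplies it by a positive function. It is the gradient of $\mathcal A$, up to a non-zero constant. It vanishes for minimal immersions into Einstein manifolds. See~\cite{GR}.
\item There are a natural scalar $Q$ and a natural differential operator $\mathsf P$ such that $\mathcal A$ is a universal non-zero multiple of $\int Q$, and
\[
e^{k\omega}\,Q^{e^{2\omega}g}=Q^g+\mathsf P^g\omega\,.
\]
If $\mathit{Ric}^g=\lambda(n-1)g$ and the immersion is minimal, then $Q=\lambda^{k/2}(k-1)!$. If also $\lambda=0$, then $\mathsf P=(-\Delta)^{k/2}$. See~\cite{CGK}.
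\end{enumerate}
In Euclidean space, the last assertion of (A) reflects the fact that the vertical cylinder over a minimal submanifold is minimal in the upper half-space model.

\subsection{Planar ends}\label{ends}

\begin{definition}
Let $k\geq3$. A minimal immersion has a \emph{planar end} at a puncture if, after a rigid motion, it maps a punctured neighborhood diffeomorphically onto the graph of a function $u:\{r>R\}\to V$ with
\begin{equation}\label{decay}
|u|+r|Du|+r^2|D^2u|=\mathcal O(r^{2-k})\,,
\end{equation}
the puncture corresponding to $r=\infty$.
\end{definition}

Such an end is complete and has finite total curvature. In even dimensions it also closes up smoothly. The proof uses the Kelvin transform, which was applied to the scalar minimal surface equation in~\cite{HW}.

\begin{lemma}\label{analytic}
If $k\geq4$ is even, then the union of a planar end with the point $\infty$ is a real-analytic submanifold of $S^n$.
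\end{lemma}

\begin{proof}
Put $y=x/r^2$ and $u(x)=|y|^{k-2}U(y)$. By~\eqref{decay}, the quantity $|U|+|y||DU|+|y|^2|D^2U|$ is bounded. In terms of the operators
\[
\mathcal D_i=|y|^2\partial_{y_i}-2y_i\,y\cdot\partial_y-(k-2)y_i\,,
\]
which have polynomial coefficients, we have
\[
u_i=|y|^{k-2}\mathcal D_iU\,,\qquad u_{ij}=|y|^{k-2}\mathcal D_i\mathcal D_jU\,,\qquad \Delta_xu=|y|^{k+2}\Delta_yU\,.
\]
The induced metric is $g_{ij}=\delta_{ij}+|y|^{2k-4}\langle\mathcal D_iU,\mathcal D_jU\rangle$. The minimal surface system $g^{ij}u_{ij}=0$ therefore becomes
\begin{equation}\label{kelvin}
\Delta_yU=|y|^{2k-8}\sum_{i,j,l}g^{il}\langle\mathcal D_lU,\mathcal D_jU\rangle\,\mathcal D_i\mathcal D_jU\,.
\end{equation}
Both $U$ and the right hand side are bounded. Hence the equation holds in the sense of distributions across $y=0$, and $U\in W^{2,p}$ near $0$ for all finite $p$. In particular $U\in C^{1,\alpha}$.

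Since $k\geq4$, Equation~\eqref{kelvin} is a quasilinear system whose coefficients are analytic in $(y,U,DU)$. Its principal part is scalar and equals $\Delta_y$ at $y=0$. So $U$ is smooth by Schauder theory, and then analytic. Finally, inversion in the unit sphere sends $(x,u(x))$ to
\[
\frac{\big(y,\;|y|^kU(y)\big)}{1+|y|^{2k-2}|U(y)|^2}\,.
\]
For even $k$ this is an analytic immersion near $y=0$.
\end{proof}

\begin{proposition}\label{closeup}
Let $k\geq4$ be even, and let $F:\Lambda\to S^n$ be a $C^1$ immersion of a closed $k$-manifold. Suppose that $P=F^{-1}(\infty)$ is finite, and that $F|_{\Lambda\setminus P}$ is minimal in $\R^n$ with planar ends. Then, after a reparametrization arbitrarily $C^1$-close to the identity, $F$ is a smooth Willmore immersion with $\mathcal A(F)=|P|\,\mathcal A(S^k)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{analytic}, each point of $\Lambda$ has a neighborhood that $F$ maps onto an analytic submanifold. These submanifolds define a second smooth atlas on $\Lambda$, which is $C^1$-compatible with the given one. Approximating the identity by a smooth diffeomorphism between the two structures gives the reparametrization. By (A), the obstruction vanishes on $\Lambda\setminus P$, and hence everywhere by continuity.

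Along $F$, the round metric is $e^{2\omega}$ times the Euclidean one, where $\omega=\log\big(2/(1+|F|^2)\big)$. By (B), the total $Q$-curvature is the limit of the integrals of $(-\Delta)^{k/2}\omega$ over an exhaustion of $\Lambda\setminus P$. By the divergence theorem it is the sum, over the ends, of the limits
\[
\lim_{R\to\infty}\,(-1)^{k/2}\int_{r=R}\partial_\nu\Delta^{k/2-1}\omega\,,
\]
where $\nu$ is the outward conormal. On each end, $g_{ij}=\delta_{ij}+\mathcal O(r^{2-2k})$ and $\omega=\log2-2\log r+\mathcal O(r^{-1})$. These expansions may be differentiated any number of times because $U$ is smooth. The error terms contribute $\mathcal O(R^{-k})$ to the integrand, and so nothing to the limit. Thus every end contributes the same amount as the single end of a plane, which closes up to a round sphere.
\end{proof}

\section{Catenoidal Necks}\label{Sec:necks}

From now on $k\geq3$ is arbitrary. Suppose that $h:D_1\to V$ is a small harmonic function and $q\in V$ is a small vector. We will show that the singular graph of $h+qG$ is close, away from the origin, to a minimal submanifold with one planar end. Unless stated otherwise, constants in this section depend only on $k$, $n$ and $\alpha$.

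\subsection{The catenoid}
For $q\in V$ and $x\neq0$, define $\rho\geq r$ by
\[
\rho^{k-1}=r^{k-1}+\frac{|q|^2}{4r^{k-1}}\,.
\]
Define also a point $X_q(x)\in\R^n$ and a linear map $N_q(x):V\to\R^n$ by
\[
X_q=\Big(\rho\,\frac xr\,,\;q\int_r^\infty\rho(t)^{2-k}\,\frac{dt}t\Big)\,,\qquad
N_qv=\Big(\frac{\langle q,v\rangle}{\rho^{k-1}}\,\frac xr\,,\;v-\frac{\langle q,v\rangle\,q}{2(r\rho)^{k-1}}\Big)\,.
\]
These are smooth in $(x,q)$ for $x\ne0$, including at $q=0$, where $X_0=(x,0)$ and $N_0v=(0,v)$.

For $q\neq0$, introduce $s\in\R$ by $r^{k-1}=\frac12|q|e^{(k-1)s}$. Then $\rho^{k-1}=|q|\cosh((k-1)s)$, and $X_q$ is the standard conformal parametrization of a catenoid in $\R^k\times\R q$ (see~\cite{FP}). Its second fundamental form has squared length $k(k-1)|q|^2\rho^{-2k}$. The end at $r=\infty$ is asymptotic to $\R^k$, and the other end lies at $r=0$.

We regard $\R^k\setminus\{0\}$ as the cylinder $\R\times S^{k-1}$, with metric $r^{-2}|dx|^2$. For every $q$, the metric induced by $X_q$ is $\rho^2$ times this one, and $N_q$ is a parallel isometric trivialization of the normal bundle. The formul\ae\ above also give the following uniformity.

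\begin{remark}\label{uniform}
Take a segment of the cylinder of unit length, and let $\rho_0$ be a value of $\rho$ on it. On this segment $\log(\rho/\rho_0)$, $dX_q/\rho_0$ and $N_q$ are bounded, together with each of their cylindrical derivatives, independently of $q$ and of the segment.
\end{remark}

\subsection{The Jacobi operator}
Let $J_q$ be the linearization of $\HH$ at $X_q$, acting on normal fields. In the trivialization $N_q$ it equals $\Delta+k(k-1)\rho^{-2k}\,q\otimes q$, where $\Delta$ is the Laplacian of the induced metric. Conjugation gives
\[
L_qv:=\rho^{1+k/2}N_q^{T}J_q\big(\rho^{1-k/2}N_qv\big)=L_0v+\mathcal V_qv\,,
\]
where
\[
L_0=(r\partial_r)^2+\Delta_{S^{k-1}}-\frac{(k-2)^2}4\,,\qquad
\mathcal V_q=\rho^{2-2k}\Big(k(k-1)\,q\otimes q-\frac{k(k-2)}4|q|^2\Big)\,.
\]
Set $\gamma=(k+1)/2$. For $j=0,2$ and $V$-valued functions $v$, let
\[
\|v\|_j=\|r^{-\gamma}v\|_{C^{j,\alpha}}\,,
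\]
with the H\"older norm taken in the cylindrical metric. We use this notation both on the whole cylinder and on the half $\{0<r\leq1\}$. The corresponding Banach spaces on the whole cylinder are denoted by $\mathcal X^j$.

\begin{lemma}\label{iso}
The operator $L_q:\mathcal X^2\to\mathcal X^0$ is an isomorphism, and its inverse is bounded independently of $q\in V$.
\end{lemma}

\begin{proof}
The indicial roots of the translation invariant operator $L_0$ are $\pm\mu_l$, where $\mu_l=\frac{k-2}2+l$ and $l=0,1,2,\dots$. Such an operator is an isomorphism between weighted H\"older spaces whenever the weight is not an indicial root~\cite{MP}. Since $\mu_1<\gamma<\mu_2$, this settles the case $q=0$.

For $q\neq0$ the potential $\mathcal V_q$ decays at both ends of the cylinder, so it defines a compact operator. Hence $L_q$ is Fredholm of index zero, and it suffices to prove injectivity. Split an element of the kernel into components parallel and orthogonal to $q$, and then into spherical harmonics. Each coefficient $a(s)$ obeys $|a|\leq Ce^{\gamma s}$ and
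\[
a''=\big(\mu_l^2-c\operatorname{sech}^2((k-1)s)\big)a\,,\qquad c\in\Big\{\frac{k(3k-2)}4\,,\,-\frac{k(k-2)}4\Big\}\,.
\]
At either end, a non-zero solution of this equation is asymptotic to a non-zero multiple of $e^{\mu_ls}$ or of $e^{-\mu_ls}$. If $l\leq1$, neither is $\mathcal O(e^{\gamma s})$ as $s\to-\infty$, so $a=0$. If $l\geq2$, the bound forces $a$ to decay exponentially at both ends, and so
\[
\int (a')^2+\big(\mu_l^2-c\operatorname{sech}^2((k-1)s)\big)a^2\,ds=0\,.
\]
The positive function $\cosh((k-1)s)^{-k/(2k-2)}$ solves the equation with $l=1$ and the larger value of $c$. The quadratic form with those parameters is therefore non-negative. Since $\mu_l>\mu_1$, it follows that $a=0$.

Finally, any two of the operators with $q\neq0$ are related by a rotation of $V$ and a dilation of $x$. A dilation multiplies both norms by the same factor, so the bound is uniform.
\end{proof}

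\subsection{The nonlinear problem}
Put $\beta=1/(2k-2)$, and let $\mathsf A=\{\frac12\leq r\leq1\}$.

\begin{proposition}\label{neck}
Let $\tau>0$ be sufficiently small. To each harmonic $h:D_1\to V$ with $\|h\|_{C^{2,\alpha}}\leq\tau$, and each $q\in V$ with $|q|\leq\tau$, one can assign a $C^1$ immersion $F_{h,q}:D_1\to S^n$ with the following properties.
\begin{enumerate}[(i)]
\item On $D_1\setminus\{0\}$ it is a $C^{2,\alpha}$ minimal immersion into $\R^n$. If $q\neq0$, it has a planar end at $0$. If $q=0$, it is a minimal immersion of all of $D_1$ into $\R^n$.
\item On $\mathsf A$ it equals $(x,\,h+qG+e)$, where $\|e\|_{C^{2,\alpha}(\mathsf A)}\leq C\tau^{1+\beta}$. The map $(h,q)\mapsto e$ is continuous for the $C^2$ topologies on $h$ and $e$.
\item For $\delta>0$, its $C^1$ distance from $(x,0)$ on $\{\delta\leq r\leq1\}$ is at most $C_\delta\tau$. If $q=0$, this holds with $\delta=0$.
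\item It is homotopic to $(x,0)$ through $C^1$ immersions $D_1\to S^n$ that have the form $(x,u(x))$ on $\mathsf A$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the ansatz.} Let $\ell(x)=h(0)+Mx$ be the first order Taylor polynomial of $h$. Define a rotation and a rigid motion of $\R^k\times V$ by
\[
O=\exp\begin{pmatrix}0&-M^T\\M&0\end{pmatrix}\,,\qquad \mathcal R(p)=Op+(0,h(0))\,.
\]
Fix a radial cut-off $\zeta$, equal to $1$ for $r\leq\frac14$ and to $0$ for $r\geq\frac12$. Put
\begin{align*}
Y&=\zeta\,\mathcal R(X_q)+(1-\zeta)\,(x,\ell+qG)\,,\\
\Theta&=\zeta\,\rho^{1-k/2}\,ON_q+(1-\zeta)\,r^{1-k/2}N_0\,.
\end{align*}
We look for $F_{h,q}$ in the form $Y+\Theta v$. Because $\rho\geq r$,
\begin{equation}\label{small}
\rho^{-k/2}r^\gamma\leq1\qquad\text{for }0<r\leq1\,.
\end{equation}
So, on every unit segment, $\Theta v/\rho_0$ has $C^{2,\alpha}$ norm at most $C\|v\|_2$. When $\tau$ and $\|v\|_2$ are small, it follows that $Y+\Theta v$ is an immersion whose normal spaces are close to the image of $\Theta$. It is then minimal exactly when
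\[
\mathcal M(v):=\rho^k\,\Theta^T\,\HH(Y+\Theta v)=0\,.
\]

\emph{Step 2: estimates.} Write $\mathcal M(v)=L_qv+\mathcal E(v)$. We claim that, for small $v$ and $v'$,
\begin{equation}\label{E}
\|\mathcal E(0)\|_0\leq C\tau^2\,,\qquad
\|\mathcal E(v)-\mathcal E(v')\|_0\leq C\big(\tau+\|v\|_2+\|v'\|_2\big)\|v-v'\|_2\,.
\end{equation}

On $\{r\leq\frac14\}$ the map $Y$ is a rigid image of $X_q$. There $\mathcal M(0)=0$, and the linearization of $\mathcal M$ is $L_q$. On a unit segment, use the scaling
\[
\HH(Y+\Theta v)=\rho_0^{-1}\,\HH(Y/\rho_0+\Theta v/\rho_0)\,.
\]
Remark~\ref{uniform} and Taylor's theorem then give
\[
|\mathcal E(v)-\mathcal E(v')|_{0,\alpha}\leq C\rho_0^{-k/2}\big(|v|_{2,\alpha}+|v'|_{2,\alpha}\big)\,|v-v'|_{2,\alpha}
\]
for the unweighted norms on that segment. With~\eqref{small}, this proves the claim in this region.

On $\{\frac18\leq r\leq1\}$ we have, with all derivatives,
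\[
Y=(x,\ell+qG)+\mathcal O(\tau^2)\,,\qquad\Theta=r^{1-k/2}N_0+\mathcal O(\tau)\,,\qquad \rho=r+\mathcal O(\tau^2)\,.
\]
Since $\ell+qG$ is harmonic, $\HH(Y)=\mathcal O(\tau^2)$. Both $L_q$ and the linearization of $\mathcal M$ differ from $L_0$ by $\mathcal O(\tau)$. This proves~\eqref{E}.

The rest of $h$ is accounted for by $v_0=r^{k/2-1}(h-\ell)$, which satisfies $L_0v_0=0$. As $h-\ell$ vanishes to second order at $0$, the $C^{2,\alpha}$ norm of $v_0$ on a unit segment at radius $r$ is at most $C\tau r^{\gamma+1/2}$. For $q\neq0$ we also have $r^{1/2}\operatorname{sech}^2((k-1)s)\leq C|q|^\beta$. Hence, for all $q$,
\begin{equation}\label{v0}
\|v_0\|_2\leq C\tau\,,\qquad\|L_qv_0\|_0=\|\mathcal V_qv_0\|_0\leq C\tau^{1+\beta}\,.
\end{equation}

\emph{Step 3: the solution.} Let $\mathsf E$ extend a function $\phi$ from the half cylinder to the whole by reflecting $r^{-\gamma}\phi$ evenly across $r=1$. Consider the following equation for $v_1\in\mathcal X^2$:
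\begin{equation}\label{fix}
v_1=-L_q^{-1}\,\mathsf E\big(\mathcal V_qv_0+\mathcal E(v_0+v_1)\big)\,.
\end{equation}
By Lemma~\ref{iso} and the estimates~\eqref{E} and~\eqref{v0}, for small $\tau$ the right hand side is a contraction of the ball $\{\|v_1\|_2\leq\tau\}$. Its fixed point obeys $\|v_1\|_2\leq C\tau^{1+\beta}$. Then
\[
F_{h,q}=Y+\Theta(v_0+v_1)
\]
is minimal on $D_1\setminus\{0\}$. On $\mathsf A$ it has the form stated in (ii), with $e=r^{1-k/2}v_1$.

To prove continuity, let $(h_i,q_i)\to(h,q)$ within the parameter set, with $h_i\to h$ in $C^2$. By the Arzel\`a--Ascoli theorem, any subsequence of the corresponding fixed points has a further subsequence that converges in $C^2_{\rm loc}$ to an element of the same ball. Apply $L_{q_i}$ to~\eqref{fix}. The resulting equation passes to the limit, even when $q=0$, because its coefficients are smooth in $(\ell,q)$ on compact subsets of the cylinder. Since $L_q$ is injective, the limit solves~\eqref{fix}, and so it is the unique fixed point for $(h,q)$. This proves (ii).

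\emph{Step 4: the origin.} If $q=0$, then near the origin $F_{h,0}=\mathcal R(x,w(x))$, where $|w|+r|Dw|\leq C\tau r^{3/2}$. So $w$ is $C^1$ and solves the minimal surface system weakly across $0$. It is therefore analytic.

If $q\neq0$, then $\rho=(b/r)\big(1+\mathcal O(r^{2k-2})\big)$ as $r\to0$, where $b=(|q|/2)^{2/(k-1)}$. Here and in Step 5 the implied constants may depend on $q$. The perturbation $\Theta(v_0+v_1)$ is $\mathcal O(\rho^{1/2-k})$. After a rigid motion we therefore have
\[
F_{h,q}=(\rho\,x/r,\,0)+\mathcal O(\rho^{2-k})\,,
\]
with the same bound for two cylindrical derivatives of the error. Taking $\rho x/r$ as a coordinate shows that this is a planar end. Moreover
\begin{equation}\label{inverted}
F_{h,q}/|F_{h,q}|^2=(x/b,\,0)+\mathcal O(r^k)\,,
\end{equation}
and the Euclidean derivative of the error is $\mathcal O(r^{k-1})$. So setting $F_{h,q}(0)=\infty$ gives a $C^1$ immersion into $S^n$. This proves (i). Property (iii) follows from the formul\ae\ for $Y$ and $\Theta$, together with the bound on $w$.

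\emph{Step 5: the regular homotopy.} First scale $v_0+v_1$ to zero, and then scale $\ell$ to zero. By Steps 1 and 4, this is a path of $C^1$ immersions of the required form. If $q=0$ we are done. Otherwise we reach a rotationally symmetric map
\[
\big(\xi(r)\,x/r,\;z(r)\,q/|q|\big)\,,\qquad\text{with }\ \xi>0\ \text{ and }\ z'<0\ \text{ on }(0,1]\,.
\]

Next we move the origin away from $\infty$ while keeping $z'<0$. Invert in the unit sphere centered on the axis at height $z(0^+)$. As in~\eqref{inverted}, the inverted profile obeys $\hat\xi=r/b+\mathcal O(r^k)$ and $\hat z=\mathcal O(r^k)$, and these expansions may be differentiated once. Replace $\hat z$ by $\hat z+t\lambda(r)$, where $\lambda$ is a cut-off equal to $1$ on $[0,r_0]$ and supported in $[0,2r_0]$. Then invert back. On $(0,r_0]$, the derivative of the new height has the sign of
\[
\Big(\hat z'(\hat\xi^2-\hat z^2)-2\hat\xi\hat\xi'\hat z\Big)-t\Big(2\hat\xi\hat\xi'+\hat z'(2\hat z+t)\Big)\,.
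\]
The first bracket is negative because $z'<0$. The second equals $2r/b^2+\mathcal O(r^{k-1})$, so it is positive if $r_0$ is small and $0\le t\leq1$. On $[r_0,1]$ the inequality $z'<0$ persists for small $t$.

Thus, for small $t>0$, we have reached an immersion into $\R^n$ with $\xi(0)=0<\xi'(0)$, and with $\xi>0$ and $z'<0$ on $(0,1]$. These conditions are preserved when $\xi$ is deformed linearly to $r$. The result is a graph over $D_1$, which we scale to zero. This proves (iv).
\end{proof}

\section{Cancelling the Mean Curvature}\label{Sec:global}

Fix an immersion $f:\Lambda\to\R^n$ as in Theorem~\ref{minimal}. Constants may now depend on $f$, but not on the small parameter $\varepsilon$.

\subsection{Magnification and flattening}
Choose a maximal set of points $p_j\in\Lambda$ whose mutual distances, in the metric induced by $f$, are at least $20\varepsilon$. There are at most $C\varepsilon^{-k}$ of them. Near $p_j$, the magnified immersion $f/\varepsilon$ is a graph over the ball $D_5$ in its tangent plane. The graph function is $\mathcal O(\varepsilon)$ in every $C^m$ norm. Multiply it by a fixed cut-off that vanishes on $D_3$ and equals $1$ outside $D_4$.

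This gives an immersion $f_\varepsilon$ that is regularly homotopic to $f$. We use its induced metric and normal connection. It has the following properties.
\begin{enumerate}[(a)]
\item There are disjoint discs $D_3^j$, centered at the $p_j$, on each of which $f_\varepsilon(x)=(x,0)$ in suitable Euclidean coordinates on $\R^n$. Normal fields on $D^j_3$ are $V$-valued functions. We write $D^j_R$ for the concentric discs.
\item The geodesic balls of radius $21$ about the $p_j$ cover $\Lambda$ with bounded overlap. They are uniformly bi-Lipschitz to Euclidean balls. Every geodesic ball of radius $R$ has volume at most $CR^k$.
\item On each unit ball, $f_\varepsilon$ is a graph that is $\mathcal O(\varepsilon)$ in every $C^m$ norm.
\end{enumerate}
H\"older norms on $\Lambda$ will mean suprema of the H\"older norms on balls of radius $\frac18$.

For a small normal field $W$, let $\mathcal N(W)$ be the component of $\HH(f_\varepsilon+W)$ normal to $f_\varepsilon$. It vanishes exactly where $f_\varepsilon+W$ is minimal. Write
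\begin{equation}\label{N}
\mathcal N(W)=\HH(f_\varepsilon)+\Delta W+\mathcal S(W)\,,
\end{equation}
where $\Delta$ is the Laplacian of the normal connection. By (c), on each ball,
\begin{equation}\label{Nest}
\|\HH(f_\varepsilon)\|_{C^{0,\alpha}}\leq C_0\,\varepsilon\,,\qquad
\|\mathcal S(W)\|_{C^{0,\alpha}}\leq C\big(\varepsilon+\|W\|_{C^{2,\alpha}}\big)\|W\|_{C^{2,\alpha}}\,.
\end{equation}

\subsection{The linear problem}
The diameter of $\Lambda$ is now of order $1/\varepsilon$, and $\Delta$ has no uniformly bounded inverse. We recover one by treating the strengths of the necks as additional unknowns.

Fix a radial cut-off $\chi$, equal to $1$ on $D_1$ and supported in the interior of $D_2$. Let $\sigma=\Delta(\chi G)$ away from the origin, and let $\sigma(0)=0$. This is a smooth function supported in $\{1\leq r\leq2\}$, and $\int\sigma=\Vol(S^{k-1})\neq0$. Let $\sigma_j$ be its copy in $D^j_3$.

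\begin{lemma}\label{linear}
For each $C^{0,\alpha}$ normal field $\phi$, there is a unique $C^{2,\alpha}$ normal field $w$ with
\begin{equation}\label{lin}
\Delta w+\sum_jq_j\sigma_j=\phi\,,\qquad q_j:=-\int\sigma_jw\in V\,.
\end{equation}
It obeys $\|w\|_{C^{2,\alpha}}+\max_j|q_j|\leq K\|\phi\|_{C^{0,\alpha}}$, with $K$ independent of $\varepsilon$.
\end{lemma}

\begin{proof}
The quadratic form associated with~\eqref{lin} is
\[
\mathcal Q(w)=\int|\nabla w|^2+\sum_j\Big|\int\sigma_jw\Big|^2\,.
\]
Since $\int\sigma\neq0$, the Poincar\'e inequality on $D_3$ gives
\[
\int_{D^j_3}|w|^2\leq C\int_{D^j_3}|\nabla w|^2+C\,\Big|\int\sigma_jw\Big|^2\,.
\]
Let $U_j$ be the ball of radius $21$ about $p_j$. The Poincar\'e inequality for the scalar function $|w|$ gives
\[
\int_{U_j}|w|^2\leq C\int_{U_j}|\nabla w|^2+C\int_{D^j_3}|w|^2\,.
\]
Summing over $j$ and using (b), we get $\mathcal Q(w)\geq c\int|w|^2$, with $c>0$ independent of $\varepsilon$. Existence and uniqueness follow from the Lax--Milgram lemma and elliptic regularity.

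To localize this estimate, fix $p\in\Lambda$ and let $\psi=\exp(-\kappa\operatorname{dist}(p,\cdot))$, where $0<\kappa\le1$. We have
\[
\int\langle\nabla w,\nabla(\psi^2w)\rangle\geq\int|\nabla(\psi w)|^2-\kappa^2\int|\psi w|^2\,.
\]
On $D^j_3$ we have $\psi=\psi(p_j)(1+\mathcal O(\kappa))$, and so
\[
\Big\langle\int\sigma_jw\,,\int\sigma_j\psi^2w\Big\rangle\geq\Big|\int\sigma_j\psi w\Big|^2-C\kappa\int_{D^j_3}|\psi w|^2\,.
\]
Testing~\eqref{lin} against $-\psi^2w$ therefore yields
\[
(c-C\kappa)\,\|\psi w\|_{L^2}^2\leq\|\psi\phi\|_{L^2}\|\psi w\|_{L^2}\,.
\]
Fix $\kappa$ with $C\kappa\leq c/2$. By the volume bound in (b), $\int\psi^2$ is bounded independently of $p$ and $\varepsilon$. Hence the $L^2$ norm of $w$ on any ball of radius $3$ is at most $C\sup|\phi|$. This bounds each $q_j$, and interior Schauder estimates complete the proof.
\end{proof}

\subsection{Proofs of the main theorems}

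\begin{proof}[Proof of Theorem~\ref{minimal}]
Let $\mathcal K$ be the set of normal fields $\phi$ that vanish on every $D_1^j$ and obey $\|\phi\|_{C^{0,\alpha}}\leq2C_0\varepsilon$. This set is convex, and it is compact in the uniform topology.

Given $\phi\in\mathcal K$, let $w$ and $q_j$ solve~\eqref{lin}. Both $\phi$ and $\sigma_j$ vanish on $D^j_1$, so $h_j=w|_{D^j_1}$ is harmonic. For small $\varepsilon$ we may apply Proposition~\ref{neck} to each pair $(h_j,q_j)$, with $\tau=2KC_0\varepsilon$. We obtain immersions $F_{h_j,q_j}$ and error terms $e_j$. Extend each $e_j$ to $\{\frac12\leq r\leq2\}$, vanishing near $r=2$, by a fixed linear extension operator that is bounded in both $C^2$ and $C^{2,\alpha}$.

Let $\Lambda^\circ$ be the complement of the interiors of the discs $D^j_{1/2}$. On $\Lambda^\circ$ define
\[
W=w+\sum_j\big(q_j\,\chi G+e_j\big)\,,
\]
where the $j$th summand is supported in $D^j_2$. Then $\|W\|_{C^{2,\alpha}}\leq C\varepsilon$. By Proposition~\ref{neck}(ii), the immersions $f_\varepsilon+W$ and $F_{h_j,q_j}$ coincide on the annulus $\mathsf A\subset D^j_1$. Together they define a $C^1$ immersion $F:\Lambda\to S^n$. The field $\mathcal N(W)$ vanishes on these annuli, and we extend it by zero to all of $\Lambda$.

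Now put
\[
T(\phi)=\phi-\mathcal N(W)\,.
\]
This vanishes on every $D^j_1$. On $\Lambda^\circ$, Equation~\eqref{lin} gives $\Delta W=\phi+\sum_j\Delta e_j$, so by~\eqref{N}
\[
T(\phi)=-\HH(f_\varepsilon)-\sum_j\Delta e_j-\mathcal S(W)\,.
\]
Every ball of radius $\frac18$ lies in $\Lambda^\circ$ or in some $D^j_1$. Hence~\eqref{Nest} and Proposition~\ref{neck}(ii) give
\[
\|T(\phi)\|_{C^{0,\alpha}}\leq C_0\varepsilon+C\varepsilon^{1+\beta}+C\varepsilon^2\leq2C_0\varepsilon
\]
for small $\varepsilon$. So $T$ maps $\mathcal K$ to itself.

The map $T$ is also continuous. Indeed, let $\phi_i\to\phi$ uniformly in $\mathcal K$. By the bound and the uniqueness in Lemma~\ref{linear}, the solutions of~\eqref{lin} converge in $C^2$. By Proposition~\ref{neck}(ii), so do the fields $W$. Therefore $T(\phi_i)\to T(\phi)$ uniformly.

By the Schauder fixed point theorem, $T$ has a fixed point, and for it $\mathcal N(W)=0$. Let $P=\{p_j:q_j\neq0\}$. Then $F$ is minimal on $\Lambda\setminus P$ and has a planar end at each point of $P$. In particular it is complete.

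To identify the regular homotopy class of $F$, let $\eta$ be a cut-off equal to $1$ near each $D^j_{1/2}$ and supported in the discs $D^j_{3/4}$. Deform $W$ linearly to $\eta W$. Then, in each $D^j_1$, run the homotopy of Proposition~\ref{neck}(iv), with the graph functions on $\mathsf A$ multiplied by $\eta$. This joins $F$ to $f_\varepsilon$ through immersions.

We now scale back, and consider the immersions $\varepsilon F$ as $\varepsilon\to0$. They are minimal with planar ends, and they are regularly homotopic to $f$. For fixed $\delta>0$, Proposition~\ref{neck}(iii) and the bound on $W$ show that the $C^1$ distance from $\varepsilon F$ to $f$ tends to zero outside the discs $D^j_\delta$ with $p_j\in P$. In the metric induced by $f$, these discs have total volume at most $C\delta^k$. A diagonal sequence with $\delta\to0$ gives the immersions $F_i$ and the sets $P_i$.

Finally, suppose that $|P_i|$ is bounded along a subsequence. We may assume that the sets $P_i$ accumulate only on a finite set. Away from that set, $F_i\to f$ in $C^1_{\rm loc}$. The weak form of the minimal surface system passes to such limits. So $f$ is minimal off a finite set, and hence everywhere. This is impossible for a closed submanifold of $\R^n$. Thus $|P_i|\to\infty$.
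\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $k<n$, the immersion $f$ misses a point of $S^n$, which we take to be $\infty$. Apply Theorem~\ref{minimal} and then Proposition~\ref{closeup}, and set $m_i=|P_i|$.
\end{proof}

\section{Examples}\label{Sec:ex}

Our theorems reduce existence to immersion theory, where the answers are classical.

\subsection{Hypersurfaces}
By Hirsch's theorem~\cite{Hirsch}, a closed orientable $k$-manifold immerses in $\R^{k+1}$ exactly when it is stably parallelizable. So, for even $k\geq4$, such a manifold admits a Willmore immersion into $S^{k+1}$ \emph{if and only if} it is stably parallelizable. This includes the torus $T^k$ and all exotic $k$-spheres~\cite{KM}. For $k=4$ the condition says that the manifold is spin and has signature zero. In the language of~\cite{AGW}, all these hypersurfaces of the round conformal infinity have vanishing minimal obstruction density.

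Every closed orientable three-manifold is parallelizable. By Theorem~\ref{minimal}, each one is the compactification of a complete immersed minimal hypersurface of finite total curvature in $\R^4$.

\subsection{Higher codimension}
By Whitney's theorem~\cite{Whitney}, every closed $k$-manifold with $k\geq2$ immerses in $\R^{2k-1}$. Hence every closed manifold of even dimension $k\geq4$ admits infinitely many conformally inequivalent Willmore immersions into $S^{2k-1}$. By (B) and Proposition~\ref{closeup}, their total $Q$-curvatures are
\[
\int_\Lambda Q=m_i\,(k-1)!\,\Vol(S^k)\,.
\]
For instance, every closed smooth four-manifold has Willmore immersions into $S^7$ with $\int Q=16\pi^2m$ for infinitely many integers $m$.

\end{document}
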